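# The contact process on expanders is local

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let G_n be a sequence of expanders with a local limit on which infections do not explode. We prove that the threshold for exponentially long survival of the contact process on G_n equals the survival threshold of the limit. For all but countably many infection rates, the metastable density equals the survival probability on the limit. The graphs may be deterministic and may have unbounded degrees and many short cycles. Only sets of linear size need to expand, and they may do so arbitrarily weakly.

## 1. The problem and the result

In the contact process with rate λ, an infected vertex recovers at rate 1 and transmits along each incident edge at rate λ. Write ξ_t^A for the infected set at time t when the initial set is A.

Mourrat and Valesin [MV] and Lalley and Su [LS] proved that, on random regular graphs, exponentially long survival begins at the lower critical value of the regular tree. Mourrat and Valesin asked for wider classes of graphs whose transition occurs at the lower critical value of the limiting graph. Jahnel, Lüchtrath and Mönch [JLM] study this question for general locally convergent sequences, together with the question of when the metastable density equals the survival probability on the limit. They prove one inequality for each. We prove the opposite inequalities for expanders.

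### Setting

Let G_n be a graph with vertex set V = V_n of size n, where n tends to infinity along some sequence. Multiple edges are allowed. Write N_r(A) for the set of vertices within distance r of A. We use three hypotheses.

**(L)** G_n converges locally, in the Benjamini–Schramm sense, to a random connected, locally finite rooted graph (G,o). Almost surely G is *non-explosive*: even without recoveries, an infection started at one vertex reaches only finitely many vertices in finite time.

**(E)** For every ε > 0 there is R such that, for all large n, |A| ≥ εn implies |N_R(A)| ≥ (1−ε)n.

**(U)** The degree of a uniformly chosen vertex of G_n is uniformly integrable in n.

Non-explosion holds if the expected number of self-avoiding paths of length j from o is at most C^j, because a given path is traversed by time t with probability at most (λt)^j/j!. Hence every locally convergent sequence of bounded-degree expanders satisfies all three hypotheses.

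Let θ(λ) be the probability, averaged over (G,o), that the process on G started from o survives forever. Put

$$\lambda_1=\inf\{\lambda:\theta(\lambda)>0\},\qquad \theta(\lambda-)=\lim_{\mu\uparrow\lambda}\theta(\mu).$$

**Theorem.** Assume (L) and (E).

**(a) Exponential survival.** Let λ > λ₁ and α > 0. There are b, c > 0 such that, for all large n and every A with |A| ≥ αn,

$$\mathbb P\big(|\xi^A_t|\ge bn\text{ for all }t\le e^{cn}\big)\ge 1-e^{-cn}.$$

**(b) Metastable density.** Let λ > λ₁. There is c₀ > 0 such that, whenever t_n → ∞ and t_n ≤ e^{c₀n},

$$\theta(\lambda-)\le\liminf_n\frac{\mathbb E|\xi^V_{t_n}|}{n}\le\limsup_n\frac{\mathbb E|\xi^V_{t_n}|}{n}\le\theta(\lambda).$$

If θ(λ−) = θ(λ), then |ξ^V_{t_n}|/n → θ(λ) in probability.

**(c) Extinction.** Assume also (U). If θ(λ) = 0, then for every γ > 0 the process ξ^V is extinct at time e^{γn} with probability tending to 1.

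**(d) Arbitrary initial sets.** Assume also (U), and let θ(λ−) = θ(λ) > 0. For t = e^{γn} with 0 < γ ≤ c₀,

$$\max_{A\subset V}\ \mathbb P\big(\xi^A_t\notin\{\emptyset,\xi^V_t\}\big)\to0 .$$

Consequently, for a uniformly chosen initial infective, the infected fraction at time t converges in law. The limit equals θ(λ) with probability θ(λ), and 0 otherwise.

By monotonicity, θ(λ−) = θ(λ) for all but countably many λ. If G is a fixed transitive graph, this holds for every λ > λ₁ (Section 8).

### The best previous results

* **General graphs.** Exponential survival holds on connected bounded-degree graphs when λ exceeds the critical value of ℤ [MMVY]. With a logarithmic loss in the exponent, this extends to all connected graphs [SV]. Exponential survival also holds when λ times the edge-isoperimetric constant is bounded below by a number larger than 1 [GMT]. Neither condition reaches λ₁ in general.
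* **The exact threshold on random graphs.** It is known for random regular graphs [LS, MV]. For the configuration model, Nam, Nguyen and Sly [NNS] prove exponential survival above the Galton–Watson threshold. These proofs use the tree structure of the limit and the randomness of G_n.
* **Local limits.** For connected graphs with an ergodic limit, [JLM] prove (c) and the upper bound in (b). They reduce the lower bound on the density to a further condition, which they describe as the main challenge. For power-law configuration models, where λ₁ = 0, the density is studied in [MVY].
* **Percolation and SIR epidemics.** Locality on expanders is known for percolation [BNP], and for directed percolation and SIR epidemics with a fixed infectious period [ABS].

### What is new

Part (a), the lower bound in (b), and part (d) are new in this generality. Part (c) is included for completeness. Together, (a) and (c) identify the exact threshold for every sequence satisfying (L), (E) and (U).

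Section 8 applies the theorem to all high-girth regular expanders, to small worlds, and to networks with households. It also gives the metastable density for Erdős–Rényi graphs and finite-variance configuration models.

We do not address the separate conjecture of [NNS] that extinction below λ₁ takes polynomial time on the configuration model.

### Method

We adapt the *susceptibility set* method of Ball, Sirl and Trapman [BST] for SIR epidemics. An individual is infected exactly when its susceptibility set, explored backwards, meets the epidemic, explored forwards. The local limit gives the probability that the susceptibility set is large. It remains to show that a large susceptibility set must meet a large epidemic.

In [BST] this last step comes from the uniform pairing of half-edges. On a fixed graph there is no such randomness, and large susceptibility sets could conceivably all drift into a small exceptional region. Lemma 2 rules this out. Long-lived infections introduced at a positive rate must coalesce, for lack of space. By self-duality, their rate of coalescence is bounded by the λ-derivative of the probability of returning to the places where they are introduced. So they must return.

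## 2. Preliminaries

We use the graphical construction [Lig], with recovery marks at rate 1 on each vertex and arrows at rate λ on each directed edge. It couples all initial sets additively, and it can be realised monotonically in λ.

The susceptibility set of A × {t}, at time s before t, is

$$\hat\xi^{A,t}_s=\{x:\text{ there is an infection path from }(x,t-s)\text{ to }A\times\{t\}\}.$$

It depends only on the marks and arrows in [t−s, t]. As a process in s, it is a contact process started from A. Moreover,

$$A\cap\xi^B_t\ne\emptyset\iff\hat\xi^{A,t}_s\cap\xi^B_{t-s}\neq\emptyset .\tag{1}$$

**Continuity.** Fix r and t. On a non-explosive graph, the probability that an infection started in N_r(o) reaches distance ρ from o by time t tends to 0 as ρ → ∞. Until it does so, its evolution depends only on the ball of radius ρ. The finite-time probabilities and bounded expectations used below are therefore continuous in the local topology at every non-explosive graph. The same holds for graphs with a marked set of vertices. In particular, (1) and (L) give

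$$\lim_{t\to\infty}\lim_{n\to\infty}\frac1n\,\mathbb E|\xi^V_t|=\lim_{t\to\infty}\lim_{n\to\infty}\frac1n\sum_v\mathbb P(\xi_t^v\ne\emptyset)=\theta(\lambda).\tag{2}$$

**Lemma 1.** For all λ, t, ε > 0 there is c > 0 such that, for all large n and all A ⊂ V,

$$\mathbb P\big(\,\big||\xi^A_t|-\mathbb E|\xi^A_t|\big|>\varepsilon n\big)\le e^{-cn}.$$

*Proof.* Call v *bad* if |N_{2ρ}(v)| > Δ, or if the susceptibility set of (v,t) reaches distance ρ from v within time t. By (L), we can choose ρ and then Δ so that the expected number of bad vertices is at most εn/4 for large n.

Let X₁ count the vertices of ξ_t^A that are not bad, and let X₂ count all bad vertices. Then X₁ ≤ |ξ_t^A| ≤ X₁ + X₂.

In each count, the indicator of v is either deterministic, or depends only on the marks and arrows in N_ρ(v), where |N_{2ρ}(v)| ≤ Δ. A greedy colouring splits the random indicators into Δ classes, each consisting of independent variables. By Hoeffding's inequality in each class, X₁ and X₂ are within εn/4 of their means, except with exponentially small probability. ∎

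## 3. A coalescence inequality

Consider any finite graph with n vertices, a finite family (B_i)_{i∈I} of vertex sets, and h > 0. Define

$$k(A)=h\,\#\{i:B_i\cap A\neq\emptyset\},\qquad Q^\mu_t(A)=\mathbb E_\mu\exp\Big(-\int_0^tk(\xi^A_s)\,ds\Big),$$

where μ is the infection rate. The quantity Q is nonincreasing in t and in μ.

**Lemma 2.** Let 0 < λ′ < λ and C = 3 + 6λ/(λ−λ′). For every L > 0,

$$\sum_{i\in I}\Big[\mathbb P_{\lambda'}(\xi^{B_i}_L\ne\emptyset)-C\big(1-Q^\lambda_{3L}(B_i)\big)\Big]\le\frac{n}{hL}.$$

*Proof.* Fix μ ∈ [λ′, λ]. Add to the graphical construction an independent Poisson process of *immigrants* (i,u) ∈ I × [0,∞), with rate h for each i. The immigrant (i,u) infects B_i at time u. Let ζ_t be the set infected at time t by all the immigrants together.

The set ζ_t misses A exactly when no immigrant meets the susceptibility set of A × {t}. Hence

$$\mathbb P(\zeta_t\cap A=\emptyset)=Q_t^\mu(A).\tag{3}$$

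Fix a set B and put q = 1 − Q^λ_{3L}(B).

*Step 1: a Russo-type formula.* Let e(A,A′) count the edges between disjoint sets A and A′. By (3),

$$g_s(A):=\mathbb E\big[e(A,\zeta_s);\,A\cap\zeta_s=\emptyset\big]=\sum_{y\notin A}e(A,\{y\})\big[Q^\mu_s(A)-Q^\mu_s(A\cup\{y\})\big].$$

Write the generator of the contact process as μ𝓘 + 𝓡, where 𝓘 describes infections and 𝓡 describes recoveries. The last display says that g_s = −𝓘Q_s^μ.

The Feynman–Kac formula gives Q_t^μ = exp(t(μ𝓘 + 𝓡 − k))**1**. Differentiating this matrix exponential in μ yields

$$-\partial_\mu Q^\mu_t(B)=\int_0^t\kappa(r,t-r)\,dr,\qquad \kappa(r,s):=\mathbb E_\mu\Big[e^{-\int_0^rk(\xi^B_z)dz}\,g_s(\xi^B_r)\Big]\ge0.\tag{4}$$

*Step 2: the probability of meeting ζ.* Fix u ∈ [0,L]. Let η_r be the set infected at time u+r from B × {u}, in the same graphical construction as ζ. Put

$$\sigma_u=\inf\{r\ge0:\eta_r\cap\zeta_{u+r}\ne\emptyset\}.$$

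While η and ζ are disjoint, each recovery mark, arrow or immigrant changes at most one of them. Their joint jump rates are then those of two independent processes. So we may compute the law of σ_u with η and ζ independent.

From a disjoint pair, a meeting occurs at rate 2μ e(η,ζ) + k(η). Introduce an alarm that rings at rate k(η_r), independently of ζ given η. Let ω be the time of its first ring. By (3) and monotonicity,

$$\mathbb P(\sigma_u=0)\le q,\qquad \mathbb P(\omega\le L)\le q.$$

Also,

$$\mathbb P(0<\sigma_u\le L,\ \sigma_u<\omega)=\mathbb E\int_0^L\mathbf 1_{\{\sigma_u>r,\ \omega>r\}}\big[2\mu\,e(\eta_r,\zeta_{u+r})+k(\eta_r)\big]\,dr .$$

The term containing k contributes at most P(ω ≤ L). In the other term, replace the event {σ_u > r} by the larger event {η_r ∩ ζ_{u+r} = ∅} and use independence. This gives

$$\mathbb P_\mu(\sigma_u\le L)\le3q+2\lambda\int_0^L\kappa(r,u+r)\,dr.\tag{5}$$

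*Step 3: averaging.* Substituting t = u + 2r and using (4),

$$\int_0^L\!\!\int_0^L\kappa(r,u+r)\,dr\,du\le\int_0^{3L}\big(-\partial_\mu Q_t^\mu(B)\big)\,dt .$$

The integral of the right side over μ ∈ [λ′, λ] is at most 3Lq. Thus (5) gives

$$\frac1{(\lambda-\lambda')L}\int_{\lambda'}^{\lambda}\!\int_0^L\mathbb P_\mu(\sigma_u\le L)\,du\,d\mu\le Cq.\tag{6}$$

*Step 4: counting.* Call an immigrant that arrives before time L *isolated* if its descendants at time L form a nonempty set disjoint from the descendants of all other immigrants. There are at most n isolated immigrants.

Write σ_{i,u} for σ_u when B = B_i. The Mecke formula for Poisson processes gives

$$n\ \ge\ h\sum_{i\in I}\int_0^L\Big[\mathbb P_{\lambda'}(\xi_L^{B_i}\neq\emptyset)-\mathbb P_\mu(\sigma_{i,u}\le L)\Big]\,du .$$

Average over μ ∈ [λ′, λ] and apply (6). ∎

## 4. A surviving infection cannot avoid a large set

From now on assume (L) and (E), and write θ₋ = θ(λ−).

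Given a vertex set W and an integer R, let H_T be the event that N_R(y) ⊂ ξ_t for some y ∈ W and some t ∈ {1,…,T}. Let H be the union of the events H_T.

The next lemma plays the role of Harris's theorem on translation-invariant initial states on lattices [Har]. It needs no homogeneity.

**Lemma 3.** For all λ, ε > 0 and R there is T such that, for all large n and every W ⊂ V with |W| ≥ n/2,

$$\frac1n\sum_{v\in V}\mathbb P_\lambda(\xi^v\text{ satisfies }H_T)\ge\theta_--\varepsilon .$$

*Proof.* Suppose not. Then, along a subsequence, there are sets W_n for which the inequality fails with T = T_n → ∞. Along a further subsequence, the marked graphs (G_n, W_n) converge locally to some (G,o,W). By (E), W is almost surely nonempty.

By continuity, the process on G started from o satisfies H with averaged probability at most θ₋ − ε. Choose λ′ < λ with θ(λ′) > θ₋ − ε. Let C be as in Lemma 2, and put δ = 1/(8C).

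*Step 1: a finite set that survives but rarely satisfies H.* Couple the processes ξ′ ⊂ ξ started from o, with rates λ′ and λ. The event

$$F=\{\xi'\text{ survives}\}\cap\{\xi\text{ does not satisfy }H\}$$

has positive probability. Fix a realisation of (G,o,W) on which it has positive probability. Let 𝓕_s be the history up to an integer time s. By Lévy's 0–1 law, for some s we have P(F | 𝓕_s) > 1−δ with positive probability.

On that event, take B = ξ′_s, which is finite. The Markov property and monotonicity give

$$\mathbb P_{\lambda'}(\xi^B\text{ survives})>\tfrac12,\qquad\mathbb P_\lambda(\xi^B\text{ satisfies }H)<\delta.\tag{7}$$

So, with positive probability, (G,o,W) contains a finite set B satisfying (7).

*Step 2: this set produces little infection near W.* Given integers r and Δ, call a vertex x *tame* if dist(x,W) ≤ r and |N_{2r+R}(x)| ≤ Δ. Let D be the set of vertices within distance r of a tame vertex.

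Suppose that a vertex within distance r of a tame vertex x is infected at a stopping time s. With probability at least p(Δ,λ) > 0, all of N_{r+R}(x) is then infected throughout [s+1, s+2]. This forces H.

Therefore, almost surely outside H, the process visits D only during a bounded time interval. By non-explosion,

$$X^B:=\int_0^\infty|\xi^B_t\cap D|\,dt<\infty\quad\text{almost surely outside }H.$$

By (7) and countable additivity, there are deterministic integers r, Δ, M ≥ 1 for which the following event has probability β > 0. The root o is tame, and some B ⊂ N_r(o) satisfies

$$\mathbb P_{\lambda'}(\xi^B\text{ survives})>\tfrac12,\qquad \mathbb P_\lambda(X^B>M)<\delta .$$

The second inequality implies

$$\mathbb E_\lambda e^{-\delta X^B/M}>(1-\delta)e^{-\delta}\ge1-2\delta.$$

*Step 3: return to G_n.* Fix L. Define tame vertices and the set D_n in (G_n, W_n) in the same way. Let I_n be the set of tame vertices x for which some B_x ⊂ N_r(x) satisfies

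$$\mathbb P_{\lambda'}(\xi^{B_x}_L\ne\emptyset)>\tfrac12,\qquad\mathbb E_\lambda\exp\Big(-\frac\delta M\int_0^{3L}|\xi^{B_x}_t\cap D_n|\,dt\Big)>1-2\delta .$$

These are strict inequalities between finite-time quantities. Continuity and the portmanteau theorem give liminf |I_n|/n ≥ β.

Apply Lemma 2 to the family (B_x)_{x∈I_n}, with h = δ/(MΔ). Each B_x lies in D_n. Each vertex belongs to at most Δ of these sets, since B_x ∩ B_{x′} ≠ ∅ implies x′ ∈ N_{2r}(x). Thus k(A) ≤ (δ/M)|A ∩ D_n|, and so 1 − Q^λ_{3L}(B_x) < 2δ.

Every summand in Lemma 2 is therefore at least 1/2 − 2Cδ = 1/4. It follows that β/4 ≤ 1/(hL). Since β and h do not depend on L, this is false for large L. ∎

## 5. Spreading the susceptibility sets evenly

For a matrix w on V × V, write w(X,S) for the sum of w(v,y) over v ∈ X and y ∈ S.

**Lemma 4.** Let λ > 0, 0 < ε ≤ 1/2 and R be given, and take T from Lemma 3. For all large n there is a nonnegative matrix w with the following properties.

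1. w(X,V) ≤ |X| for every X ⊂ V.
2. w(V,S) ≥ (θ₋ − 2ε)n whenever |S| ≥ (1−ε²)n.
3. For all A, X ⊂ V and all integers m ≥ 0 and K ≥ T,

$$\sum_{t=m+1}^{m+K}\mathbb E|\xi^A_t\cap X|\ \ge\sum_{u=m}^{m+K-T}\mathbb E\,w\big(X,N_R(\xi^A_u)\big).\tag{8}$$

*Proof.* Fix W with |W| ≥ n/2. Run the process from v until the first time τ ∈ {1,…,T} at which it contains N_R(y) for some y ∈ W. Let Y be the first such y in a fixed ordering of V. If there is no such time, put τ = ∞. Define

$$w_W(v,y,s)=\mathbb P(\tau=s,\ Y=y),\qquad w_W(v,y)=\sum_{s=1}^Tw_W(v,y,s).$$

Property 1 holds for w_W.

Apply the same stopping rule to the susceptibility set of (v,t). For s ≤ min(t,T), the event {τ = s, Y = y} depends only on the time interval [t−s, t]. It is therefore independent of ξ^A_{t−s}. If it occurs and y ∈ N_R(ξ^A_{t−s}), then v ∈ ξ_t^A by (1). Hence

$$\mathbb P(v\in\xi^A_t)\ge\sum_{s=1}^{\min(t,T)}\sum_yw_W(v,y,s)\,\mathbb P\big(y\in N_R(\xi^A_{t-s})\big).$$

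Summing over v ∈ X and over t gives (8) for w_W. Properties 1 and 3 pass to convex combinations of the matrices w_W.

For property 2, consider a finite zero-sum game. One player chooses W with |W| ≥ n/2. The other chooses S with |S| ≥ (1−ε²)n. The payoff to the first player is w_W(V,S).

Given any distribution of S, take W = {y : P(y ∉ S) ≤ ε}. Markov's inequality gives |V∖W| ≤ εn ≤ n/2. By Lemma 3,

$$\mathbb E\,w_W(V,S)\ge(1-\varepsilon)\,w_W(V,W)\ge(1-\varepsilon)(\theta_--\varepsilon)n\ge(\theta_--2\varepsilon)n .$$

By von Neumann's minimax theorem, some convex combination of the w_W achieves this bound against every S. ∎

## 6. Proof of part (a)

Since λ > λ₁, we have θ₋ > 0. Put a = min(α, θ₋/20) and ε = θ₋/4.

By (E), choose R such that |X| ≥ an/4 implies |N_R(X)| ≥ (1−ε²)n for large n. Take T and w from Lemma 4. Then

$$w(V,N_R(X))\ge10an\qquad\text{whenever }|X|\ge an/4.\tag{9}$$

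*Step 1: removing an exceptional set.* We use the standard maximal-set argument for extracting an expander. Let Z be a largest set satisfying

$$|Z|\le an,\qquad w(V\setminus Z,N_R(Z))\le2|Z| .$$

The empty set satisfies both conditions, so Z exists. We claim that

$$w(V\setminus Z,N_R(X))\ge2|X|\qquad\text{for all }X\subset V\setminus Z\text{ with }|X|\le an.\tag{10}$$

Suppose X violates (10). Then X is nonempty, and Z′ = Z ∪ X satisfies w(V∖Z′, N_R(Z′)) ≤ 2|Z′|. By maximality, an < |Z′| ≤ 2an. But then (9) and property 1 give

$$w(V\setminus Z',N_R(Z'))\ge10an-2an>2|Z'|.$$

This contradiction proves (10).

*Step 2: growth within a bounded time.* Choose an integer J ≥ 1 with 2^J > JT. We claim that, for all large n,

$$|A|\ge an/4\ \Longrightarrow\ \mathbb E|\xi^A_t|\ge an/2\ \text{ for some }t=t(A)\in\{1,\dots,JT\}.\tag{11}$$

Suppose that (11) fails for A. By Lemma 1, P(|ξ_u^A| > an) = o(1) for 1 ≤ u ≤ JT, uniformly in such A. Applying (10) to ξ_u^A∖Z gives

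$$\mathbb E\,w\big(V\setminus Z,N_R(\xi^A_u)\big)\ge2\,\mathbb E|\xi^A_u\setminus Z|-o(n)\qquad(1\le u\le JT).$$

For u = 0, the left side is at least 9an, by (9) and property 1.

Put

$$S_j=\sum_{t=1}^{jT}\mathbb E|\xi_t^A\setminus Z|,\qquad S_0=0.$$

Apply (8) with X = V∖Z, m = 0 and K = (j+1)T. For large n we obtain

$$S_{j+1}\ge2S_j+8an\qquad(0\le j<J).$$

Thus S_J ≥ 8an(2^J − 1) ≥ 8anJT. But the failure of (11) gives S_J ≤ anJT/2. This proves (11).

*Step 3: iteration.* Put b = ae^{−JT}/8. From a state A with |A| ≥ an/4, run the process for a round of length t(A). Call the round successful if both of the following hold:

* it ends with at least an/4 infected vertices;
* at least bn vertices of A receive no recovery mark during it.

By (11), Lemma 1 and a binomial tail bound, a round fails with probability at most e^{−3cn}. Here c > 0 does not depend on A or n.

At least bn vertices are infected throughout a successful round, and another round can start when it ends. Each round lasts at least one unit of time. The Markov property and a union bound over ⌈e^{cn}⌉ rounds prove (a). ∎

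## 7. Proof of parts (b), (c) and (d)

**Lemma 5.** Let λ > λ₁ and α > 0, and take b, c from (a). For every ε ∈ (0, θ₋/2) there is K such that the following holds for large n. If |A| ≥ αn and m is an integer in [0, e^{cn} − K], then

$$\mathbb E|\xi^A_t|\ge(\theta_--3\varepsilon)n\quad\text{for some }t\in\{m+1,\dots,m+K\}.$$

*Proof.* Choose R such that |X| ≥ bn implies |N_R(X)| ≥ (1−ε²)n. Apply Lemma 4 with this R and ε, and take X = V in (8). By (a) and property 2, each term on the right of (8) is at least (1−e^{−cn})(θ₋ − 2ε)n. Take K ≥ 2T/ε and divide by K. ∎

**Proof of (b).** Take c from (a) with α = 1, and put c₀ = c/2. The process ξ_t^V is stochastically decreasing in t. So Lemma 5, with A = V and m = ⌈t_n⌉, gives the lower bound.

The same monotonicity, together with (2) and Lemma 1, gives

$$\mathbb P\big(|\xi^V_{t_n}|>(\theta(\lambda)+\varepsilon)n\big)\to0\quad\text{for every }\varepsilon>0.$$

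This implies the upper bound. If θ₋ = θ(λ), the mean density converges to θ(λ). Combined with the last display, this gives convergence in probability. ∎

For (c) and (d), fix γ > 0. A set X dies out within one unit of time if each of its vertices receives a recovery mark and sends no arrow. By (U), there is therefore α > 0 such that |X| ≤ αn implies

$$\mathbb P(\xi^X_1=\emptyset)\ge(1-e^{-1})^{|X|}\exp\Big(-\lambda\sum_{x\in X}\deg x\Big)\ge e^{-\gamma n/2}.\tag{12}$$

**Proof of (c).** By (2), there is a fixed t with E|ξ_t^V| ≤ αn/2 for large n. By Markov's inequality and (12), any state dies out within time t+1 with probability at least e^{−γn/2}/2. Repeat this over the consecutive blocks of length t+1 in [0, e^{γn}]. ∎

**Proof of (d).** We show that there is a constant T* such that, for large n and every A,

$$\mathbb P\big(\xi^A_{T^*}\in\{\emptyset,\xi^V_{T^*}\}\big)\ge\tfrac12e^{-\gamma n/2}.\tag{13}$$

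Once the event ξ_t^A ∈ {∅, ξ_t^V} occurs, it holds at all later times.

If |A| ≤ αn, then (13) follows from (12). Otherwise, combine (2) with Lemma 5, taking ε small and m a large constant. Since θ₋ = θ(λ), there is a time t ≤ m + K with

$$\mathbb E|\xi^V_t\setminus\xi^A_t|\le\alpha n/2 .$$

With probability at least 1/2, this difference has at most αn vertices. By (12), it then has no descendants at time t+1 with probability at least e^{−γn/2}. In that case ξ^A_{t+1} = ξ^V_{t+1} by additivity. This proves (13) with T* = m + K + 1.

Now apply (13) in consecutive blocks of length T*. In each block, compare ξ^A with a process restarted from V at the beginning of the block. The original process ξ^V lies between the two. This proves the first assertion.

For a uniformly chosen vertex v, duality gives P(ξ_t^v ≠ ∅) = E|ξ_t^V|/n. The second assertion now follows from (b). ∎

## 8. Examples

**Checking (E).** Under (U), hypothesis (E) follows from this condition:

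**(E′)** For every ε > 0 there is δ > 0 such that, for large n, every cut with at least εn vertices on each side has at least δn edges.

Indeed, (U) turns δn boundary edges into δ′n boundary vertices, and we may take R = ⌈1/δ′⌉.

**Random graphs.** Suppose (L) holds in probability, the average degree converges in probability to the finite mean degree of o, and (E) holds with high probability for each ε. A diagonal argument gives classes of graphs, of probability tending to 1, such that every sequence drawn from them satisfies (L), (E) and (U). The constants in the theorem can be chosen uniformly over these classes, since otherwise a diagonal sequence would contradict the theorem. So its conclusions hold with high probability.

**Continuity of θ.** Let G be a fixed transitive graph and λ₁ < λ′ < λ. In the monotone coupling, let F be the event of survival at some rate below λ. By non-explosion, the process up to a fixed time s is almost surely unchanged when λ is lowered by a sufficiently small random amount. Hence P(F | 𝓕_s) ≥ θ(λ′) on the event {ξ_s ≠ ∅}. By Lévy's 0–1 law, F holds almost surely on survival at rate λ. Thus θ(λ−) = θ(λ).

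**1. High-girth expanders.** Consider any sequence of d-regular expanders with girth tending to infinity. Its threshold is the lower critical value of the d-regular tree. At every larger rate, the metastable density is the survival probability on the tree. This extends the supercritical theorem of [LS, MV] from random regular graphs to all such sequences, including the explicit high-girth Ramanujan graphs.

**2. Small worlds.** Add a uniform perfect matching to a discrete torus with edges of a fixed range. The local limit is the transitive "big world" of Durrett and Jung [DJ].

To check (E′), note that a cut is determined by the edges it contains in a fixed spanning tree of the torus. So at most e^{f(δ)n} cuts contain at most δn torus edges, where f(δ) → 0 as δ → 0. For a fixed cut with both sides of size at least εn, the expected number of matching edges across it is at least εn/2. By Azuma's inequality, this number is at least εn/4 except with probability e^{−c(ε)n}. A union bound with small δ gives (E′).

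Exponential survival therefore holds for all λ > λ₁. Durrett and Jung, working in discrete time, expected this but proved it only after adding mean-field infections. Our theorem gives the continuous-time statement without that modification.

**3. Configuration models and Erdős–Rényi graphs.** Take i.i.d. degrees distributed as D, with finite variance and E[D(D−2)] > 0. In a graph with N vertices, the giant component has (ρ + o(1))N vertices for some ρ > 0. It converges locally to the unimodular Galton–Watson tree conditioned to be infinite [vdH]. This tree is non-explosive by the path-counting criterion of Section 1.

Condition on the degree sequence. We use the following consequence of [BR, Theorem 2 and Sections 3–4]. For every η > 0 there are p < 1 and c > 0 such that, after retaining each edge with probability p, a component with at least (ρ−η)N vertices remains with probability at least 1 − e^{−cN}.

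With high probability, the giant has at most (ρ+η)N vertices and all other components have o(N) vertices. Suppose also that the giant has a cut with at most δN edges and at least 3ηN vertices on each side. Percolation deletes this cut with probability at least (1−p)^{δN}, and then no component of size (ρ−η)N remains. So such a cut exists with probability at most e^{−cN}(1−p)^{−δN} + o(1). This tends to 0 for small δ, which proves (E′).

The theorem thus applies to the giant component and identifies its metastable density. It also applies to the supercritical Erdős–Rényi giant. Given its degrees, that graph is a configuration model conditioned on being simple, an event whose probability is bounded away from 0.

**4. Networks with households.** The network of [BST] is a finite-variance configuration model together with a partition of the vertices into cliques of a fixed size. Contracting the cliques gives another configuration model, which we assume to be supercritical. Contraction changes sizes and distances by bounded factors, so the giant component inherits (E) from Example 3. Its local limit is a non-explosive tree of cliques.

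The theorem identifies the threshold and the metastable density of the SIS epidemic on this network. For a related community model, [KSV] give criteria for the threshold to be zero.

**The role of expansion.** Hypothesis (E) cannot simply be dropped. A disjoint union of expanders of very slowly growing size has the same local limit as its components, but the process on it dies out in subexponential time. Our proof does not decide whether connectedness can replace (E).
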